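\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Int}{\mathrm{Int}\,}
\newcommand{\Skel}{\mathrm{Skel}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fF}{\mathfrak{F}}

\title{Weinstein cobordisms with an overtwisted concave end}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify up to Weinstein homotopy all Weinstein structures on a cobordism of dimension $2n\geq 6$ whose concave boundary has an overtwisted component. A complete invariant is the contact structure on the convex boundary, which may be tight, together with the relative homotopy class of the symplectic form as a non-degenerate $2$-form. In particular, Liouville homotopic Weinstein structures on such a cobordism are Weinstein homotopic. For any other non-empty concave boundary the same holds after one local stabilization.
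\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $W$ be a compact connected cobordism from $Y_-$ to $Y_+$. By Cerf theory, any two handlebody presentations of $W$ are related by handle moves. When $W$ carries a Liouville form, the corresponding uniqueness problem for Weinstein handlebodies is the following.

\smallskip
\centerline{\em Are Liouville homotopic Weinstein structures Weinstein homotopic?}
\smallskip

\noindent The question is raised in \cite{CE12,E18} and recalled by \'Alvarez-Gavela, Eliashberg and Nadler in \cite[Section 2.3]{AGEN26}. It matters because handlebodies, and their refinements such as cotangent buildings, describe a manifold up to Weinstein homotopy, while the symplectically natural relation is Liouville homotopy. The answer is positive when both structures are flexible, by the classification of Cieliebak and Eliashberg \cite{CE12}, which rests on Murphy's $h$-principle \cite{Mur12}. The preprint \cite{Muk19} considers the question under additional hypotheses on the path of Liouville fields.

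In this article we answer the question for all Weinstein structures, flexible or not, on cobordisms of dimension $2n\geq6$ with an overtwisted concave end. In fact we classify these structures. An {\em almost Liouville structure} on $W$ is a non-degenerate $2$-form, not necessarily closed, which near $Y_\pm$ is the symplectization of a contact form. During a homotopy of almost Liouville structures the positive boundary moves through genuine contact structures. We say that $W$ is {\em of Weinstein type} if it is built from $Y_-$ with smooth handles of index at most $n$. Our main result is Theorem \ref{thm:class}, which reads as follows.

\begin{theorem}\label{thm:intro}
Let $W$ be a connected cobordism of Weinstein type and dimension $2n\geq 6$. Fix a contact structure on $Y_-$ which is overtwisted on at least one component. Then $\lambda\mapsto d\lambda$ induces a bijection
$$
\frac{\{\text{Weinstein structures on }W\}}{\text{Weinstein homotopy}}
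\;\longrightarrow\;
\frac{\{\text{almost Liouville structures on }W\}}{\text{homotopy}},
$$
where all structures and homotopies induce the given contact structure on $Y_-$.
\end{theorem}

\begin{cor}\label{cor:intro}
On a connected cobordism of dimension $2n\geq6$, two Liouville homotopic Weinstein structures whose concave boundary has an overtwisted component are Weinstein homotopic.
\end{cor}

There is no hypothesis on the attaching spheres, which may be non-loose, nor on the contact structure on $Y_+$. We will see that one of these structures is homotopic to a flexible one exactly when $Y_+$ is overtwisted. Thus the classes with tight $Y_+$ all lie outside the flexible classification. For $W=[0,1]\times Y$ the theorem turns the isotopy problem for arbitrary contact structures on $Y$ into a problem about Weinstein homotopy.

For a general concave boundary we prove a stable statement. Casals, Murphy and Presas \cite{CMP19} constructed a Weinstein structure on $[0,1]\times S^{2n-1}$ which goes from an overtwisted sphere to the standard one. Implanting it below a Darboux ball of $Y_-$ changes neither the manifold $W$ nor the contact structure on $Y_+$. We call this operation {\em overtwisted stabilization}.

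\begin{theorem}\label{thm:intro-stab}
Let $W$ be connected, of dimension $2n\geq 6$, with $Y_-\neq\varnothing$. Two Weinstein structures on $W$ which are homotopic as almost Liouville structures relative to $Y_-$ become Weinstein homotopic after one overtwisted stabilization.
\end{theorem}

This applies in particular to the complement of a standard ball in a Weinstein domain. We do not know how to remove the stabilization in that case, and the question above remains open for Weinstein domains.

The existence half of Theorem \ref{thm:intro} is essentially due to Casals, Murphy and Presas \cite{CMP19}. We include a proof to keep track of the relative homotopy class. Eliashberg and Murphy \cite{EM23} extended existence to Liouville cobordisms of any topological type. Our contribution is uniqueness. Its proof moves the cobordism of \cite{CMP19} along a Liouville trajectory from one end of $W$ to the other. Below an overtwisted end this cobordism can be cancelled. At the top it can be carried along any path of contact structures, and it leaves behind an overtwisted tube which makes the rest of $W$ flexible. A second tube controls the contact structure on the level between the two parts. Connected sums along trajectories appear in \cite{CMP19,Co14}, and the reordering of handles behind the move is the one used in Lazarev's stacking construction \cite{L20}.

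\subsection{Summary of sections}
Section \ref{sec:cob} fixes conventions and states the results that we use from the literature.

Section \ref{sec:op} defines overtwisted tubes and overtwisted stabilization, and proves the sliding and cancellation lemmas.

Section \ref{sec:class} contains the proofs of the results stated above.

Section \ref{sec:app} gives applications to flexibility, to contact structures and to Weinstein subdomains.

\section{Weinstein cobordisms}\label{sec:cob}
Throughout, $n\geq3$, contact structures are co-oriented, and $W$ is a compact connected oriented $2n$-dimensional cobordism with $Y_\pm\neq\varnothing$.

\subsection{Forms with cylindrical ends}
To avoid rescaling whenever we glue, we work on the completion
$$X=\big((-\infty,0]\times Y_-\big)\cup W\cup\big([0,\infty)\times Y_+\big).$$
We write $s$ for the real coordinate on the ends. The words {\em near the ends} mean outside a compact set, which in a compact family is independent of the parameter. A map is {\em cylindrical} if near the ends it has the form $(s,y)\mapsto(s+f(y),g(y))$.

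\begin{definition}
A {\em Liouville form} on $X$ is a $1$-form $\lambda$ such that $d\lambda$ is symplectic and $\lambda=e^s\alpha_\pm$ near the ends. The contact forms $\alpha_\pm$ on $Y_\pm$ are the {\em ends} of $\lambda$. The form is {\em Weinstein} if its Liouville field has a Morse Lyapunov function which is of the form $s+f(y)$ near the ends. A {\em Weinstein homotopy} is a path of Liouville forms admitting a path of such functions, where we allow finitely many birth-death moments.
\end{definition}

These are the notions of \cite{CE12}, transported to $X$ by completing and truncating. We write $\lambda\simeq\lambda'$ if there is a Weinstein homotopy with fixed negative end, and denote by $\fW(\alpha_-)$ the set of equivalence classes with negative end $\alpha_-$.

A Weinstein form is {\em ordered} if it has a Lyapunov function whose critical points of index $n$ lie on one level, above all the others. Every Weinstein form is homotopic with fixed ends to an ordered one, see \cite[Chapter 12]{CE12}. If $W$ is of Weinstein type, it is built from $Y_+$ with handles of index at least $n\geq3$. Hence $Y_+$ is connected and $\pi_1(Y_+)\to\pi_1(W)$ is an isomorphism. For an ordered form, the level just below the critical points of index $n$ is connected too.

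\begin{definition}
An {\em almost Liouville form} is a non-degenerate $2$-form $\eta$ on $X$ which equals $d(e^s\alpha_\pm)$ near the ends. A {\em free form} is defined in the same way, except that near the positive end we only require $\eta=e^s(ds\wedge\alpha+\omega)$ for some forms $\alpha,\omega$ on $Y_+$.
\end{definition}

We denote by $\fF(\alpha_-)$ the set of homotopy classes of almost Liouville forms with negative end $\alpha_-$. A free form induces an almost contact structure on $Y_+$, namely $\ker\alpha$ with the conformal class of $\omega$. By the homotopy extension property, a deformation of this almost contact structure lifts to a deformation of the free form, and the same holds in families.

\begin{lemma}\label{lm:Gray}
Let $\alpha_{t,r}$, $(t,r)\in[0,1]^2$, be contact forms on $Y_+$. There is a family of cylindrical diffeomorphisms $G_{t,r}$ of $X$, supported in the positive end, such that $G_{t,0}=\Id$ and $G_{t,r}^*(e^s\alpha_{t,0})=e^s\alpha_{t,r}$ near that end. We have $G_{t,r}=\Id$ for those $t$ for which $\alpha_{t,r}$ is independent of $r$. The same holds for the negative end.
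\end{lemma}
\begin{proof}
Apply Gray's theorem in the variable $r$, lift the isotopy to the symplectization, and cut off the vector field which generates it.
\end{proof}

Let $\lambda$ be a Liouville form on $X$, and let $\eps$ be one on $\R\times Y_-$ whose positive end is the negative end of $\lambda$. Put $T_c(s,y)=(s+c,y)$. For $c\ll0$ the forms $e^cT_{-c}^*\eps$ and $\lambda$ glue to a form on $X$, the {\em concatenation} $\eps*\lambda$. We define $\lambda*\eps$ in the same way for a form $\eps$ on $\R\times Y_+$. Concatenation is well defined and associative up to homotopy with fixed ends. It applies to Weinstein forms, to Weinstein homotopies and to $2$-forms.

\subsection{Known $h$-principles}
Recall that a Weinstein cobordism is {\em flexible} if it can be cut into elementary cobordisms, in each of which the attaching spheres of the handles of index $n$ form a loose Legendrian link.

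\begin{theorem}[Cieliebak--Eliashberg, \cite{CE12}]\label{thm:CE}
Let $W$ be of Weinstein type. All homotopies below fix the negative end.
\begin{enumerate}
\item[(a)] Every free form is homotopic through free forms to $d\lambda$ for a Weinstein form $\lambda$.
\item[(b)] If $X=\R\times Y$, every flexible Weinstein form is Weinstein homotopic, with both ends fixed, to one whose Liouville field has no zeros.
\item[(c)] Let $\lambda_0,\lambda_1$ be flexible, and let $\eta_t$ be a path of free forms from $d\lambda_0$ to $d\lambda_1$. Then there is a Weinstein homotopy $\lambda_t$ such that the paths $d\lambda_t$ and $\eta_t$ are homotopic with fixed endpoints through free forms.
\end{enumerate}
\end{theorem}

Part (a) is the existence theorem \cite[Theorem 13.1]{CE12}. Parts (b) and (c) are the first and second Weinstein deformation theorems \cite[Theorems 14.1 and 14.3]{CE12}. These take as input a homotopy of Morse functions without critical points of index greater than $n$, which for $n\geq3$ is supplied by the two-index theorem of Hatcher--Wagoner and Igusa; see also \cite[Sections 4 and 5]{CE14}. The first deformation theorem fixes the positive end up to a constant factor, which we remove by Lemma \ref{lm:Gray}.

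\begin{theorem}[Borman--Eliashberg--Murphy, {\cite[Theorem 1.2]{BEM15}}]\label{thm:BEM}
Let $Y$ be closed and connected, and fix an embedding in $Y$ of the overtwisted disk with its contact germ. The inclusion of the space of contact structures with this germ into the space of almost contact structures with this germ is a weak homotopy equivalence.
\end{theorem}

\begin{theorem}[\cite{MNPS13,BEM15}, see also \cite{CMP19}]\label{thm:loose}
In a connected contact manifold of dimension at least $5$, a Legendrian link whose complement contains an overtwisted disk is loose.
\end{theorem}

\begin{theorem}[Casals--Murphy--Presas, {\cite[Proposition 8.5]{CMP19}}]\label{thm:CMP}
There is a Weinstein structure on $[0,1]\times S^{2n-1}$ whose concave boundary is overtwisted and whose convex boundary is the standard contact sphere.
\end{theorem}

\section{Operations on Weinstein cobordisms}\label{sec:op}

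\subsection{The local model}
Let $B\subset\R^{2n-1}$ be the closed unit ball, with the contact form $\alpha_{\rm st}=dz+\sum(x_idy_i-y_idx_i)$. The contact dilations $(x,y,z)\mapsto(\delta x,\delta y,\delta^2z)$, $0<\delta\leq1$, map $B$ into itself.

\begin{lemma}\label{lm:model}
There exist a closed ball $b\subset\Int B$, a contact form $\beta$ on $B$, and a $1$-form $\mu$ on $\R\times B$ with $d\mu$ symplectic, such that:
\begin{enumerate}
\item $\beta=\alpha_{\rm st}$ outside $b$, and $\Int b$ contains an overtwisted disk $D$ for $\beta$;
\item $\mu=e^s\alpha_{\rm st}$ outside $\R\times b$ and for $s\gg0$, while $\mu=e^s\beta$ for $s\ll0$;
\item the Liouville field of $\mu$ has an ordered Morse Lyapunov function $\psi$ which equals $s$ outside a compact subset of $\R\times b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Order the cobordism of Theorem \ref{thm:CMP} and let $C$ be its completion. Stable manifolds have dimension at most $n$, so some trajectory $\gamma$ of the Liouville field $Z$ runs from the negative end to the positive end. Let $q\in S^{2n-1}$ be the point at which it arrives. For a small neighborhood $Q$ of $q$, the flow of $Z$ extends the parametrization of the positive end to an embedding
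$$\big([0,\infty)\times S^{2n-1}\big)\cup(\R\times Q)\to C.$$
It pulls the Liouville form back to the standard form on the symplectization.

After shrinking $Q$, this embedding extends to a diffeomorphism $\R\times S^{2n-1}\to C$ which takes $\partial_s$ to $Z$ near the negative end. Indeed, $C$ is a smooth product and arcs in it are unknotted. The framing of $\gamma$ is no obstruction, because we do not prescribe the diffeomorphism on the negative end.

Identify $S^{2n-1}\setminus\{q\}$ with $(\R^{2n-1},\ker\alpha_{\rm st})$ so that $S^{2n-1}\setminus Q$ lies in the interior of a ball $b\subset \Int B$, and lift this identification to the symplectizations. This gives $\mu$ and $\beta$. To obtain $\psi$, take a Lyapunov function equal to $s$ for large $|s|$, and interpolate it with $s$ over $Q$ by a cutoff function independent of $s$.
\end{proof}

We fix this model once and for all. A {\em chart} in a contact manifold $(Y,\alpha)$ is a contact embedding $u:B\to Y$. To {\em shrink} a chart is to precompose it with a dilation. Any two charts in one component are joined by a path of charts. A chart lifts uniquely to a translation-equivariant embedding $\R\times B\to\R\times Y$ which pulls $e^s\alpha$ back to $e^s\alpha_{\rm st}$.

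\begin{definition}
Replace $e^s\alpha_{\rm st}$ by $\mu$ on the image of this lift. We obtain a Weinstein form $\eps_u$ on $\R\times Y$ with positive end $\alpha$. Its negative end is denoted by $\sigma_u\alpha$. If $u$ is a chart in the negative end of $\lambda$, then $\eps_u*\lambda$ is the {\em overtwisted stabilization} of $\lambda$ at $u$.
\end{definition}

Thus $\sigma_u$ replaces the standard contact structure on $u(B)$ by $\ker\beta$. We use the same notation for contact structures, and for almost contact structures which are standard on $u(B)$.

\subsection{Tubes}
\begin{definition}
Let $\eta$ be a free form and $u$ a chart in its negative end. A {\em tube over $u$} is a cylindrical embedding $j:\R\times B\to X$, running from the negative to the positive end, such that $j^*\eta=d(e^s\alpha_{\rm st})$ and $j$ is the lift of $u$ near the negative end. Near the positive end it covers an embedding $k:B\to Y_+$, the {\em exit} of the tube. We let $\sigma_j\eta$ be the result of replacing $d(e^s\alpha_{\rm st})$ by $d(e^s\beta)$ on the tube.
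\end{definition}

If $\eta$ is almost Liouville with ends $\alpha_\pm$, then $k$ is a chart, and $\sigma_j\eta$ is almost Liouville with ends $\sigma_u\alpha_-$ and $\sigma_k\alpha_+$.

We say that $u$ {\em passes through} a Liouville form $\lambda$ if all trajectories which start over $u(B)$ reach the positive end. The flow then defines a tube with $j^*\lambda=e^s\alpha_{\rm st}$. Replacing $e^s\alpha_{\rm st}$ by $e^s\beta$ on it gives a Liouville form $\sigma_u\lambda$. It has the same Liouville field as $\lambda$, so $\sigma_u$ preserves Weinstein forms and Weinstein homotopies.

\begin{lemma}\label{lm:pass}
Let $\lambda_t$ be a Weinstein homotopy with fixed negative end. Every non-empty open subset of $Y_-$ contains a chart which passes through $\lambda_t$ for all $t$.
\end{lemma}
\begin{proof}
Let $N\subset[0,1]\times Y_-$ consist of the pairs $(t,y)$ for which the trajectory of $\lambda_t$ over $y$ fails to reach the positive end. This set is compact. Each such trajectory lies in the stable manifold of a zero, which has dimension at most $n$. Stable manifolds of non-degenerate zeros vary smoothly with $t$, and there are finitely many birth-death points. Hence the projection of $N$ to $Y_-$ is covered by the smooth images of countably many manifolds of dimension at most $n<2n-1$. It is therefore compact and nowhere dense.
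\end{proof}

\begin{definition}
A chart $u$ in $Y$ is {\em inessential} if the component of $Y$ containing it has an overtwisted disk disjoint from $u(B)$.
\end{definition}

\begin{lemma}\label{lm:flex}
If $u$ passes through an ordered Weinstein form $\lambda$, then $\sigma_u\lambda$ is flexible. If $u$ is inessential, then $\eps_u$ is flexible.
\end{lemma}
\begin{proof}
The level just below the critical points of index $n$ is connected. (In the second case we ignore the other components of $Y$, over which there are no zeros.) This level contains an overtwisted disk whose trajectories all reach the positive end. In the first case the disk lies in the tube, and in the second it lies over the complement of $u(B)$. It is therefore disjoint from the attaching link, and Theorem \ref{thm:loose} applies.
\end{proof}

Tubes also exist for forms which are not closed.

\begin{lemma}\label{lm:tubes}
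Let $W$ be of Weinstein type. The following hold after shrinking the chart $u$.
\begin{enumerate}
\item[(a)] Any given almost Liouville form is homotopic with fixed ends to one which has a tube over $u$.
\item[(b)] Let $\eta_t$ be a path of free forms with fixed negative end, and let $j_0,j_1$ be tubes over $u$ for $\eta_0,\eta_1$. The path can be deformed, keeping its endpoints and its negative end fixed, so that $j_0,j_1$ extend to a path of tubes $j_t$ over $u$. If the $\eta_t$ are almost Liouville, their positive ends can be kept fixed too.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (b); part (a) is the same argument with a single arc.

Since $Y_+$ is connected, $\pi_1(Y_+)\to\pi_1(W)$ is onto and $\dim X\geq6$, the cores $j_i(\cdot,0)$ are joined by a path of embeddings $\gamma_t:\R\to X$. We take them to be independent of $t$ near $-\infty$ and of the form $(s+c_t,y_t)$ near $+\infty$.

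Consider the bundle over $[0,1]\times\R$ whose fiber at $(t,s)$ consists of the linear symplectic isomorphisms
$$\big(T_{(s,0)}(\R\times B),d(e^s\alpha_{\rm st})\big)\to\big(T_{\gamma_t(s)}X,\eta_t\big)$$
taking $\partial_s$ to $\gamma_t'(s)$. For large $S$, the differentials of $j_0$, of $j_1$ and of the lift of $u$ give a section over three sides of the rectangle $[0,1]\times[-S,S]$. Extend it over the rectangle, and then to $s\geq S$ by translation.

Suppose that the positive ends are contact. The fiber is a torsor over the stabilizer of a vector in $Sp(2n)$, which retracts to $Sp(2n-2)$. By the parametric Darboux theorem, it is thus weakly equivalent to the space of germs of charts at $y_t$ with the conformal factor at the origin determined by $c_t$. So in this case we may assume that for $s\geq S$ the section is the differential of the lifts of a path of charts, joining the exits of $j_0$ and $j_1$.

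Now thicken $\gamma_t$ to a path of cylindrical embeddings $j_t$ of $\R\times U$, where $U$ is a neighborhood of $0\in B$. We choose them to have these differentials, and to agree with the maps already specified for $t=0,1$ and near the ends. The forms $j_t^*\eta_t$ and $d(e^s\alpha_{\rm st})$ coincide along $\R\times0$. Interpolating between them with a cutoff function on $U$ of sufficiently small support preserves non-degeneracy, and changes nothing where they already agree. Finally, shrink $u$ into the region where the cutoff equals $1$.
\end{proof}

\subsection{Sliding and cancellation}
\begin{lemma}[Sliding]\label{lm:slide}
Let $u$ pass through a Weinstein form $\lambda$, with exit $k$. Then there is a Weinstein homotopy with fixed ends from $\eps_u*\lambda$ to $\sigma_u\lambda*\eps_k$.

Likewise, let $j$ be a tube over $u$ for an almost Liouville form $\eta$, with exit $k$. Then $d\eps_u*\eta$ is homotopic with fixed ends to $\sigma_j\eta*d\eps_k$.
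\end{lemma}
\begin{proof}
Use the coordinates $(s,x)\in\R\times B$ of the tube. For $c\in\R$, let $\lambda^c$ equal $\lambda$ outside the tube and $e^cT_{-c}^*\mu$ inside it. This is a smooth family of Liouville forms with ends $\sigma_u\alpha_-$ and $\alpha_+$. It equals $\eps_u*\lambda$ for $c\ll0$ and $\sigma_u\lambda*\eps_k$ for $c\gg0$.

Let $\phi$ be a Morse Lyapunov function for $\lambda$, and let $\rho(x)$ be a cutoff function supported in $\Int B$ and equal to $1$ near $b$. The Liouville field of $\lambda$ is $\partial_s$ on the tube, so $(1-\rho)\phi+\rho s$ is again a Morse Lyapunov function. It equals $s$ near $\R\times b$. Replacing it there by $c+\psi(s-c,x)$ gives a smooth family of Morse Lyapunov functions for $\lambda^c$.

For the second assertion, insert $d(e^cT_{-c}^*\mu)$ in the tube $j$.
\end{proof}

\begin{lemma}[Cancellation]\label{lm:cancel}
Let $u$ be an inessential chart in $(Y_-,\alpha_-)$. Given finitely many Weinstein forms $\lambda$ and almost Liouville forms $\eta$ with negative end $\alpha_-$, there is one cylindrical diffeomorphism $\Psi$ of $X$, supported in the negative end, such that:
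\begin{itemize}
\item each $\eps_u*\lambda$ is Weinstein homotopic with fixed ends to $\Psi^*\lambda$;
\item each $d\eps_u*\eta$ is homotopic with fixed ends to $\Psi^*\eta$.
\end{itemize}
In particular, a Weinstein homotopy $\eps_u*\lambda_0\simeq\eps_u*\lambda_1$ yields a Weinstein homotopy $\lambda_0\simeq\lambda_1$ with the same path of positive ends, up to reparametrization.
\end{lemma}
\begin{proof}
By Lemma \ref{lm:flex} and Theorem \ref{thm:CE}(b), the form $\eps_u$ is homotopic with fixed ends to a Weinstein form $\eps'$ without zeros. Every trajectory of $\eps'$ runs from one end to the other. Hence the identity map near the positive end extends to a diffeomorphism $\Psi'$ of $\R\times Y_-$ which takes the Liouville field of $\eps'$ to $\partial_s$. It is cylindrical, and $\eps'=\Psi'^*(e^s\alpha_-)$.

Choose $c\ll0$ suitable for concatenation with all the given forms, and extend $\Psi=T_c\Psi'T_{-c}$ to $X$ by the identity. Then $\eps'*\lambda=\Psi^*\lambda$ and $d\eps'*\eta=\Psi^*\eta$. For the last assertion, pull back the resulting homotopy $\Psi^*\lambda_0\simeq\Psi^*\lambda_1$ by $\Psi^{-1}$.
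\end{proof}

\section{The classification}\label{sec:class}

\subsection{Paths of contact structures}
Theorem \ref{thm:CE}(c) controls the path of contact structures on $Y_+$ only up to homotopy through almost contact structures. Theorem \ref{thm:BEM} does not improve this directly, because it requires a continuous choice of overtwisted disk. The next lemma provides what we need.

Let $\cC\subset\cA$ be the spaces of contact and almost contact structures on the closed connected oriented manifold $Y_+$, and let $\cE$ be the space of orientation preserving embeddings $B\to Y_+$. Define three subspaces of $\cA\times\cE$ by the following conditions on a pair $(a,k)$:
\begin{align*}
\cA_0&:\quad k^*a\text{ is standard at the origin},\\
\cA_B&:\quad k^*a\text{ is standard on }B,\\
\cA_D&:\quad k^*a=\ker\beta\text{ near the overtwisted disk }D.
\end{align*}
Let $\cC_B\subset\cA_B$ and $\cC_D\subset\cA_D$ be the subspaces where $a$ is contact.

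\begin{lemma}\label{lm:paths}\
\begin{enumerate}
\item[(a)] If $(a_t,k_t)$ is a path in $\cA_B$ with endpoints in $\cC_B$, then $\sigma_{k_t}a_t$ is homotopic in $\cA$, with fixed endpoints, to a path in $\cC$.
\item[(b)] Let $(\zeta_t,h_t)$ be a path in $\cC_B$, and let $\xi_t$ be a path in $\cC$ which is homotopic to $\zeta_t$ in $\cA$ with fixed endpoints. Then there is a path of charts $m_t$ for $\xi_t$, with $m_0=h_0$ and $m_1=h_1$, such that $\sigma_{h_t}\zeta_t$ and $\sigma_{m_t}\xi_t$ are homotopic in $\cC$ with fixed endpoints.
\end{enumerate}
\end{lemma}
\begin{proof}
By isotopy extension, all five spaces of pairs fiber over $\cE$. Theorem \ref{thm:BEM} says that $\cC_D\to\cA_D$ is a weak equivalence on fibers, so it is a weak equivalence. The assignment $(a,k)\mapsto(\sigma_ka,k)$ is a map of pairs
$$\sigma:(\cA_B,\cC_B)\to(\cA_D,\cC_D).$$
This proves (a).

For (b), note that $\cA_0\to\cA$ is a Serre fibration. Its fiber over $a$ is weakly equivalent, by taking the differential at the origin, to the bundle of conformally symplectic frames of $a$. Lifting the given homotopy, we find that $(\zeta_t,h_t)$ is homotopic in $\cA_0$, with fixed endpoints, to a path of the form $(\xi_t,m_t)$. The map $\cC_B\to\cC$ is a fibration by Gray's theorem. By the parametric Darboux theorem, its fibers include as weak equivalences into those of $\cA_0\to\cA$. So we may assume that the $m_t$ are charts.

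The two paths now form a loop $\ell$ in $\cC_B$ which is contractible in $\cA_0$. Almost contact structures are sections of a bundle and $B$ contracts to the origin, so $\cA_B\to\cA_0$ is a weak equivalence on the fibers over $\cE$. Hence $\ell$ is contractible in $\cA_B$. Then $\sigma\ell$ is contractible in $\cA_D$, and therefore in $\cC_D$. Projecting to $\cC$ proves (b).
\end{proof}

\subsection{Uniqueness after one stabilization}
Here is the precise form of Theorem \ref{thm:intro-stab}. It makes no assumption on the contact structure on $Y_-$.

\begin{theorem}\label{thm:stab}
Let $\lambda_0,\lambda_1$ be Weinstein forms with negative end $\alpha_-$. Let $\eta_t$ be a path of almost Liouville forms from $d\lambda_0$ to $d\lambda_1$, with negative end $\alpha_-$ and positive ends $\alpha_t$. Then for every chart $u$ in $Y_-$ there is a Weinstein homotopy
$$\eps_u*\lambda_0\simeq\eps_u*\lambda_1$$
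whose path of positive ends is $\alpha_t$, up to reparametrization.
\end{theorem}
\begin{proof}
{\em Step 1: choice of the chart.} Let $u_r$ be a path of charts, and apply Lemma \ref{lm:Gray} to $\sigma_{u_r}\alpha_-$ to get diffeomorphisms $G_r$. The forms $(G_r^{-1})^*(\eps_{u_r}*\lambda_i)$ have ends independent of $r$. Hence the assertion for $u_1$ implies the assertion for $u_0$, and it suffices to treat one chart in each component of $Y_-$.

We may assume that $\lambda_0$ and $\lambda_1$ are ordered. By Lemma \ref{lm:pass}, applied twice, we may assume that $u$ passes through both.

\smallskip
{\em Step 2: the first tube.} By Lemma \ref{lm:tubes}(b), after shrinking $u$ and deforming $\eta_t$, the tubes defined by the two Liouville flows extend to a path of tubes $j_t$ for $\eta_t$. Let $k_t$ be their exits, and put $\alpha_t'=\sigma_{k_t}\alpha_t$. Then $\sigma_{j_t}\eta_t$ is a path of almost Liouville forms from $d(\sigma_u\lambda_0)$ to $d(\sigma_u\lambda_1)$, with negative end $\sigma_u\alpha_-$ and positive ends $\alpha_t'$.

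The forms $\sigma_u\lambda_i$ are flexible by Lemma \ref{lm:flex}. So Theorem \ref{thm:CE}(c) gives a Weinstein homotopy $\nu_t$ with fixed negative end and with $\nu_i=\sigma_u\lambda_i$ for $i=0,1$. The path $\zeta_t$ of contact structures which it induces on $Y_+$ is homotopic in $\cA$, with fixed endpoints, to the path $\xi_t=\ker\alpha'_t$.

\smallskip
{\em Step 3: the second tube.} By Lemma \ref{lm:pass} there is a chart $v$ in $(Y_-,\sigma_u\alpha_-)$ which passes through every $\nu_t$, lies in the same component as $u$, and is disjoint from $u(B)$. It is inessential because of the overtwisted disk $u(D)$. Let $h_t$ be its exit for $\nu_t$. Then $\sigma_v\nu_t$ is a Weinstein homotopy with fixed negative end which induces $\sigma_{h_t}\zeta_t$ on $Y_+$.

Lemma \ref{lm:paths}(b) provides charts $m_t$ for $\xi_t$, with $m_i=h_i$ for $i=0,1$, and a homotopy in $\cC$ from $\sigma_{h_t}\zeta_t$ to $\sigma_{m_t}\xi_t$ with fixed endpoints. Choose contact forms along this homotopy and apply Lemma \ref{lm:Gray}. Pulling back $\sigma_v\nu_t$ by $G_{t,1}$ gives a Weinstein homotopy $\tau_t$ with fixed negative end such that
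$$\tau_i=\sigma_v\sigma_u\lambda_i\quad(i=0,1),\qquad\text{and the positive end of }\tau_t\text{ is }\sigma_{m_t}\alpha_t'.$$

\smallskip
{\em Step 4: restoring the positive end.} The form $\eps_{m_t}$ goes from $\sigma_{m_t}\alpha'_t$ to $\alpha_t'$, and the form $\eps_{k_t}$ goes from $\alpha'_t$ to $\alpha_t$. Both are Weinstein homotopies on $\R\times Y_+$. Hence
$$\tau_t*\eps_{m_t}*\eps_{k_t}$$
is a Weinstein homotopy on $X$ with fixed negative end and with positive ends $\alpha_t$. For $i=0,1$, two applications of Lemma \ref{lm:slide} give homotopies with fixed ends
$$
\sigma_v\sigma_u\lambda_i*\eps_{h_i}*\eps_{k_i}\;\simeq\;\eps_v*\sigma_u\lambda_i*\eps_{k_i}\;\simeq\;\eps_v*\eps_u*\lambda_i .
$$
Therefore $\eps_v*\eps_u*\lambda_0\simeq\eps_v*\eps_u*\lambda_1$. Since $v$ is inessential, Lemma \ref{lm:cancel} allows us to cancel $\eps_v$.
\end{proof}

\subsection{Overtwisted concave ends}
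\begin{theorem}[Classification]\label{thm:class}
Let $W$ be of Weinstein type, and let $\alpha_-$ be overtwisted on some component of $Y_-$. Then the map $\fW(\alpha_-)\to\fF(\alpha_-)$ is a bijection.
\end{theorem}
\begin{proof}
For injectivity, apply Theorem \ref{thm:stab} with an inessential chart $u$, and cancel $\eps_u$ by Lemma \ref{lm:cancel}.

For surjectivity, let $\eta$ be an almost Liouville form with ends $\alpha_\pm$. By Theorem \ref{thm:CE}(a) there are a Weinstein form $\lambda$ and a path of free forms $\eta_t$ from $d\lambda$ to $\eta$. Choose an inessential chart $u$ which passes through $\lambda$. By Lemma \ref{lm:tubes} we may assume that $\eta$ has a tube $j_1$ over $u$, and that it is joined to the tube of $\lambda$ by a path of tubes $j_t$ for $\eta_t$. Let $k_t$ be their exits, and let $a_t$ be the almost contact structures induced by $\eta_t$ on $Y_+$.

The path $\sigma_{j_t}\eta_t$ induces $\sigma_{k_t}a_t$ on $Y_+$. By Lemma \ref{lm:paths}(a) and homotopy extension, it can be deformed with fixed endpoints to a path of almost Liouville forms from $d(\sigma_u\lambda)$ to $\sigma_{j_1}\eta$. Use Lemma \ref{lm:Gray} to make the positive ends of this path constant, keeping its final point fixed. Its initial point becomes $d\lambda'$, where $\lambda'$ is a pullback of $\sigma_u\lambda$ and hence is Weinstein. Thus $d\lambda'$ is homotopic to $\sigma_{j_1}\eta$ with fixed ends.

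Now $\lambda''=\lambda'*\eps_{k_1}$ is a Weinstein form. By Lemmas \ref{lm:slide} and \ref{lm:cancel}, the almost Liouville forms
$$d\lambda'',\qquad\sigma_{j_1}\eta*d\eps_{k_1},\qquad d\eps_u*\eta,\qquad\Psi^*\eta$$
are homotopic with fixed ends. So the Weinstein form $(\Psi^{-1})^*\lambda''$ represents the class of $\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
Let $\lambda_t$ be a Liouville homotopy between Weinstein forms. By Lemma \ref{lm:Gray} there is a cylindrical isotopy $F_t$, with $F_0=\Id$, such that the forms $F_t^*\lambda_t$ have a fixed negative end. Their differentials are a path of almost Liouville forms, so $\lambda_0\simeq F_1^*\lambda_1$ by Theorem \ref{thm:class}. The Weinstein homotopy $F_{1-t}^*\lambda_1$ joins $F_1^*\lambda_1$ to $\lambda_1$.
\end{proof}

Theorem \ref{thm:stab} and Lemma \ref{lm:cancel} preserve the path of positive ends. So if the Liouville homotopy has fixed ends, the Weinstein homotopy can be chosen with fixed ends as well.

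\section{Applications}\label{sec:app}
In this section $\alpha_-$ is overtwisted on some component of $Y_-$.

\subsection{Flexibility is determined by the convex boundary}
\begin{cor}\label{cor:flex}
A Weinstein form with negative end $\alpha_-$ is Weinstein homotopic to a flexible one if and only if its positive end is overtwisted.
\end{cor}
\begin{proof}
Suppose that $\lambda$ is ordered and has an overtwisted positive end. Overtwisted disks are nowhere dense, so by Lemma \ref{lm:pass} there is an inessential chart $u$ which passes through $\lambda$ and whose exit $k$ is also inessential. Lemmas \ref{lm:slide} and \ref{lm:cancel} give
$$\lambda\simeq(\Psi^{-1})^*(\sigma_u\lambda*\eps_k).$$
Both factors are flexible by Lemma \ref{lm:flex}, and hence so is their concatenation.

Conversely, let $\lambda$ be flexible. Every almost contact structure is homotopic to an overtwisted contact structure \cite{BEM15}. So $d\lambda$ is homotopic through free forms to an almost Liouville form with overtwisted positive end. By Theorem \ref{thm:class} and the first part, the latter is represented by a flexible form $\lambda'$. Theorem \ref{thm:CE}(c) gives $\lambda\simeq\lambda'$, so the positive end of $\lambda$ is overtwisted by Gray's theorem.
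\end{proof}

\subsection{Contact structures as Weinstein concordances}
\begin{cor}
Let $(Y,\xi_-)$ be a closed connected overtwisted contact manifold of dimension at least $5$. The Weinstein homotopy classes of Weinstein structures on $[0,1]\times Y$ with concave boundary $\xi_-$ are in bijection with the deformation classes of pairs consisting of a contact structure $\xi$ on $Y$ and a path of almost contact structures from $\xi_-$ to $\xi$.
\end{cor}
\begin{proof}
Up to a contractible choice, a non-degenerate $2$-form on $[0,1]\times Y$ is a path of almost contact structures on $Y$. So the second set is $\fF(\alpha_-)$, and Theorem \ref{thm:class} applies.
\end{proof}

\subsection{Weinstein subdomains}
\begin{cor}
Let $\lambda$ be a Weinstein form with negative end $\alpha_-$, and let $(V,\lambda_V)$ be a Weinstein domain smoothly embedded in $\Int W$ with codimension zero. Suppose that:
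\begin{enumerate}
\item $d\lambda$ is homotopic through almost Liouville forms, with fixed negative end, to a form $\eta$ which equals $d\lambda_V$ on $V$;
\item $W\setminus\Int V$ is connected and of Weinstein type as a cobordism from $Y_-\sqcup\partial V$ to $Y_+$.
\end{enumerate}
Then $\lambda\simeq\lambda'$, where $\lambda'=\lambda_V$ on a domain obtained by shrinking $V$ along its Liouville flow, and this domain is a union of components of a sublevel set of a Lyapunov function for $\lambda'$.
\end{cor}
\begin{proof}
The Liouville flow identifies $V\setminus\Skel(V)$ with $(-\infty,0]\times\partial V$. So $X\setminus\Skel(V)$ is the completion of $W\setminus\Int V$, and $\eta$ is an almost Liouville form on it. Its negative end has an overtwisted component. Represent its class by a Weinstein form using Theorem \ref{thm:class}.

This form equals $\lambda_V$ near $\Skel(V)$. It therefore extends to a Weinstein form $\lambda'$ on $X$ with the required sublevel set. The forms $d\lambda'$ and $d\lambda$ have the same class in $\fF(\alpha_-)$, so $\lambda\simeq\lambda'$ by Theorem \ref{thm:class}.
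\end{proof}

\begin{example}
Both hypotheses hold when $V$ is a smooth ball with any Weinstein structure, embedded preserving orientation. Thus the one cobordism of Theorem \ref{thm:CMP} contains, up to Weinstein homotopy, every exotic Weinstein ball of dimension $2n$ as a Weinstein subdomain.
\end{example}

\end{document}
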